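\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollary}{Corollary}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mc}{\mathcal{M}_{n,d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rk}{\operatorname{rk}}

\title{Adjacency matrices of random digraphs:\\ the sharp exponent of singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
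Let $M$ be the adjacency matrix of a uniformly random $d$-regular directed graph on $n$ vertices. We prove that $M$ is singular with probability $(d/n)^{(1+o(1))d}$ whenever $d\to\infty$ and $d/n\to0$, at arbitrary rates. The exponent is that of the event that two rows coincide. More generally, for fixed $k$ the corank is at least $k$ with probability $(d/n)^{(k+o(1))d}$. The proof follows a null vector through the moduli $2,4,8,\dots$, one binary digit at a time. Its main tool is an anti-concentration property for sums of randomly permuted residues, which holds for moduli almost as large as the number of values such a sum can take.
\end{abstract}

\noindent{\small\bf AMS 2020 Classification:} {\small 60B20, 60C05, 05C80, 15B52.}

\noindent{\small\bf Keywords:} {\small adjacency matrices, anti-concentration, corank, random regular digraphs, singularity, sparse matrices, switching.}

\tableofcontents

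\section{Introduction}

Let $\Mc$ be the set of $n\times n$ matrices with $0/1$ entries in which all row sums and all column sums equal $d$. These are the adjacency matrices of $d$-regular digraphs on $n$ vertices, where loops are permitted and multiple edges are not. Throughout, $M$ is uniformly distributed on $\Mc$ and
$$p_{n,d}:=\P\{M\text{ is singular}\}.$$
Exchanging zeros and ones shows that $p_{n,d}=p_{n,n-d}$ for $0<d<n$.

The problem of showing that $p_{n,d}\to0$ for $3\le d\le n-3$ is the directed form of a question of Vu \cite{Vu}. Cook \cite{Cook} proved $p_{n,d}=O(d^{-c})$ when $\min(d,n-d)\ge C\ln^2n$. Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} obtained
$$p_{n,d}\le C\ln^3d/\sqrt d\qquad\text{for } C\le d\le cn/\ln^2n,$$
and asked for an estimate that improves with $n$. They later removed one logarithm \cite{LLTTY2}.

Since then, the two ends of the range have been treated by different methods. For fixed $d\ge3$, invertibility was proved by Huang \cite{Huang} and by M\'esz\'aros \cite{Mes} (see also \cite{NW}). Huang's bound is a negative power of $n$, and Nguyen and Pan \cite{NP} improved it to $n^{-1/3+o(1)}$. For $d$ proportional to $n$, Jain, Sah and Sawhney \cite{JSS} proved an exponentially small bound. Extensions of that result to large corank and to undirected graphs appear in \cite{LYY} and \cite{SWYY}.

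The expected answer comes from the simplest obstruction. Two given rows of $M$ agree with probability roughly $\binom nd^{-1}$, and one expects equal rows or columns to be the main cause of singularity (see \cite{NP} for fixed $d$). This leads to the following question.

\smallskip
{\it Is it true that, as $d\to\infty$ and $d/n\to 0$,
\begin{equation}\tag{$*$}\label{question}
p_{n,d}=\binom nd^{-1+o(1)}\,?
\end{equation}}

For independent entries the corresponding exponent was found by Tikhomirov \cite{Tikh}. Precise asymptotics are due to Litvak and Tikhomirov \cite{LT} for sparse Bernoulli matrices and to Hu, Song and Wu \cite{HSW} for random signs. For regular digraphs with $d=o(n)$, we are not aware of an earlier upper bound that decays faster than a power of $n$.

Our main result answers \eqref{question} affirmatively and also covers every fixed corank.

\begin{theoremA}
For every $\eps\in(0,1)$ and every integer $k\ge1$ there is $C=C(\eps,k)$ such that, whenever $C\le d\le n/C$,
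$$\Big(\frac dn\Big)^{(1+\eps)kd}\le\P\{\rk M\le n-k\}\le\Big(\frac dn\Big)^{(1-\eps)kd}.$$
In particular, $p_{n,d}=(d/n)^{(1+o(1))d}$ as $d\to\infty$ and $d/n\to0$.
\end{theoremA}

No relation between the growth of $d$ and that of $n$ is assumed. For a large fixed $d$, the theorem replaces $n^{-1/3+o(1)}$ by $n^{-(1-\eps)d}$. Combined with \cite{Huang} and \cite{JSS}, it gives a single estimate for all degrees.

\begin{corollary}
There are absolute constants $c,C>0$ such that $p_{n,d}\le C\binom nd^{-c}$ for all $3\le d\le n-3$.
\end{corollary}

Our argument does not identify the factor hidden in the $o(1)$. In particular, it does not show that a typical singular matrix has two equal rows or columns. It also does not apply to undirected graphs.

\smallskip

We now describe the method. The arguments of \cite{Cook,LLTTY} end by shuffling two rows while keeping their sum. The determinant is linear under this operation, but the operation has at most $4^d$ outcomes, far fewer than $\binom nd$. Shuffling many rows provides enough outcomes and destroys the linearity. The approach of \cite{Huang,Mes,NW,NP} avoids determinants by counting null vectors modulo a prime. It relies on a local limit theorem for the frequencies of the residues, and so needs a prime smaller than $n$.

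We also count null vectors, but modulo $2^K\approx(n/d)^{(1-\eps)d}$, and we do so by induction on the exponent. A solution modulo $2^\ell$ extends to a solution modulo $2^{\ell+1}$ when a vector of carries in $\F_2^n$ vanishes. We expand this condition in characters. To estimate them, we divide the rows into groups of about $a=(n/d)^{1-\eps}$ rows. Characters that are nearly constant on the groups are summed exactly over the new digit. Every other character cancels when we shuffle inside the groups, using only those shuffles that preserve the equations modulo $2^\ell$. A group admits roughly $a^d$ arrangements per row, and this is what determines $K$.

The cancellation comes from the next theorem, which may be useful elsewhere. We write $\Z_N=\Z/N\Z$. A {\it lift} of an array over $\Z_N$ is an array over $\Z_{2N}$ that reduces to it.

\begin{theoremB}
For all $\eps,\delta\in(0,1/2)$ there are $c,C>0$ with the following property. Let $m,D\ge C$ be integers and let $N$ be a power of two with $2\le N\le m^{(1-\eps)D}$. Let $v\in\Z_{2N}^m$, and let $B\subset[m]$ satisfy $\delta m\le|B|\le(1-\delta)m$. Let $\pi_1,\dots,\pi_D$ be independent uniform permutations of $[m]$. For $x\in\Z_{2N}^{D\times m}$ put $X_i=\sum_{l\le D}x_{l,\pi_l(i)}$ and
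$$\Phi(x)=\E_\pi\Big[\ind\{X\equiv v \bmod N\}\,(-1)^{\sum_{i\in B}(X_i-v_i)/N}\Big].$$
If $\bar x$ is uniform on $\Z_N^{D\times m}$, then
$$\E\max_{x\text{ a lift of }\bar x}|\Phi(x)|\le N^{-m}e^{-cmD}.$$
\end{theoremB}

Here $N^{-m}$ is the average probability that $X\equiv v \bmod N$. Thus the theorem says that, on this event, the next digits of the sums have almost unbiased parity, even if the next digits of $x$ are chosen adversarially. Averaging over the coefficients, instead of classifying them, is in the spirit of \cite{Tikh}.

Theorem~B requires the lower digits to be random, and a null vector of $M$ is not independent of $M$. We therefore prove more than a bound on the number of solutions. We show that the restriction of a solution to the columns met by one group behaves like a uniform solution of the equations of that group alone. This statement at level $\ell$ gives the cancellation, and the cancellation gives the statement at level $\ell+1$.

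\smallskip

Section~\ref{s:exp} contains the expansion properties that we need. In Section~\ref{s:anti} we prove Theorem~B and set up the shuffling. Section~\ref{s:inv} carries out the induction and proves Theorem~A. The proofs of Theorems~A and~B are self-contained.

\section{Expansion modulo two for random digraphs}\label{s:exp}

\subsection{Notation and preliminaries}

We write $\one$ for the vector of ones and $\ind$ for indicators. A vector $y\in\F_2^n$ is identified with its support, and $|y|$ is its weight. We use the bound $\sum_{j\le xn}\binom nj\le e^{H(x)n}$ for $x\le1/2$, where $H(x)=-x\ln x-(1-x)\ln(1-x)$.

Put $L=n/d$. Except in Section~\ref{s:B}, the parameters are chosen in the following order. First fix $k$ and let $\eps>0$ be smaller than a suitable absolute constant. Next let $\gamma\in(0,\eps/100)$ be sufficiently small in terms of $\eps$. Finally, let $d$ and $L$ be sufficiently large in terms of $\eps,\gamma,k$. All inequalities between parameters are asserted under these assumptions. Set
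$$a=\lceil L^{1-\eps}\rceil,\qquad r=\lceil\ln^2L\rceil,\qquad w_0=\gamma n/16,\qquad K=\lfloor(1-11\eps)d\log_2L\rfloor .$$
For any prescribed $\delta>0$ we may assume that
$$n\le L^{\delta d},\qquad rK\le\delta ad,\qquad ad\le\delta n .$$

Fix a partition of the rows into {\it groups} $I_1,\dots,I_{n'}$ with $a\le|I_g|\le2a$, and put $I_0=\emptyset$. Let $S_g$ be the set of columns that have a one in some row of $I_g$. Thus $S_0=\emptyset$ and $|S_g|\le2ad$.

It is convenient to list the ones of each row in an independent uniformly random order. The {\it slot} $(i,l)$ then holds the column of the $l$-th one of row $i$. For a set $F$ of positions, $F\subset M$ means that $M$ has ones at all of them. The following estimate is a form of McKay's switching bound \cite{McKay}.

\begin{lemma}\label{l:slot}
Let $F$ be a set of at most $nd/2$ positions with $\P\{F\subset M\}>0$, of which $f_i$ lie in row $i$. For $(i,j)\notin F$,
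\begin{equation}\label{mckay}
\P\{M_{ij}=1\mid F\subset M\}\le\frac{(d-f_i)d}{nd-|F|-2d^2}.
\end{equation}
Consequently, if at most $\rho nd$ slots have been exposed, where $\rho\le1/2$, then the next slot holds any given column with conditional probability at most $\kappa/n$, where
$$\kappa=(1-\rho-2/L)^{-1}\le3.$$
The same holds with rows and columns interchanged.
\end{lemma}

\begin{proof}
Suppose that $F\cup\{(i,j)\}\subset M$. At least $nd-|F|-2d^2$ ones $(i',j')\notin F$ satisfy $M_{ij'}=M_{i'j}=0$. Replacing the ones $(i,j),(i',j')$ by $(i,j'),(i',j)$ gives a matrix in $\Mc$ that contains $F$. Each such matrix arises in at most $(d-f_i)d$ ways, which proves \eqref{mckay}. Given the exposed slots, the $d-f_i$ remaining ones of row $i$ are in uniformly random order. This gives the second assertion.
\end{proof}

We often combine this lemma with the fact that, if each of $q$ successive events has conditional probability at most (at least) $p$, then the number that occur is stochastically at most (at least) $\mathrm{Bin}(q,p)$.

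\subsection{Sparse vectors}

In this subsection we estimate the probability that a small set of rows has constant sum modulo two. All products $M^Ty$ are taken over $\F_2$. Reduction modulo two is a familiar way of handling sparse null vectors; see, for example, \cite{FKS}.

\begin{prop}\label{p:sparse}
{\rm(i)} Let $1\le j\le r$. With probability at least $1-L^{-(1-2\eps)jd}$, there is no $j$-dimensional subspace of $\F_2^n$ all of whose elements $y$ have $|y|\le3\eps n$ and $M^Ty$ constant.

{\rm(ii)} With probability at least $1-e^{-rd/10}$, there are no $g\in\{0,\dots,n'\}$ and $y$ disjoint from $I_g$ such that $r/2\le|y|\le3\eps n$ and $M^Ty$ is constant outside $S_g$.
\end{prop}

Both parts follow from a bound for a single vector.

\begin{lemma}\label{l:parity}
Let $y$ be disjoint from $I_g$, with $|y|\le n/4$, and let $1\le q\le\min(|y|d,n/100)$ be an integer. Then
$$\P\{M^Ty\text{ is constant outside }S_g\}\le2\Big(\frac{12(|I_g|d+2q)}n\Big)^{q/2}.$$
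\end{lemma}

\begin{proof}
Fix the value of the constant. Expose the rows of $I_g$, and then all slots of the rows of $y$ except the last $q$. Let $J$ be the set of columns outside $S_g$ whose parity is wrong at this stage. We may assume that $|J|\le q$.

Call one of the last $q$ slots {\it old} if its column lies in $S_g\cup J$ or is held by an earlier one of these $q$ slots. If all parities end up correct, the column of each slot that is not old must occur again. So at least $q/2$ slots are old. By Lemma~\ref{l:slot}, each slot is old with conditional probability at most $3(|I_g|d+2q)/n$. A union bound over at most $2^q$ sets of slots and two constants finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sparse}]
For weights between $L/100$ and $3\eps n$ take $q=\lfloor n/100\rfloor$. The base in Lemma~\ref{l:parity} is at most $0.36<1/e$. Hence, for each $g$, these weights contribute at most
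\begin{equation}\label{largew}
2e^{H(3\eps)n}e^{-n/250}\le e^{-n/1000}.
\end{equation}
For a weight $w\le L/100$ we take $q=wd$ and use $\binom nw\le(edL/w)^w$.

(i) Here $g=0$. With $x=24w/L\le0.24$ we have $edL/w=24ed/x\le x^{-\eps d/2}$. So weight $w$ contributes at most $2(x^w)^{(1-\eps)d/2}$. The numbers $(24w/L)^w$ decrease with ratio at most $2/3$ in our range. Thus the weights $2j\le w\le L/100$ contribute at most $4(48j/L)^{(1-\eps)jd}$.

It remains to treat subspaces in which all weights are below $2j$. The average weight in a binary subspace is half the size of its support, so the support has fewer than $4j$ elements. Also $M^Ty=0$ on the subspace, because $|M^Ty|\le 2jd<n$. A basis in reduced echelon form gives $j$ rows, each of which is a sum modulo two of other rows of the support. Their $jd$ ones therefore lie in the at most $4jd$ columns met by those other rows. By Lemma~\ref{l:slot} and a union bound, this has probability at most $(2n)^{4j}(12j/L)^{jd}$. Since $j\le r$, the sum of the three contributions is at most $L^{-(1-2\eps)jd}$.

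(ii) Now put $x=24(a+w)/L\le0.36$, which bounds the base in Lemma~\ref{l:parity}. If $w\ge a$, then $L/w\le48/x\le x^{-5}$. If $w<a$, then $x\le L^{-\eps/2}$. In both cases $L/w\le x^{-2/\eps}$, and hence $edL/w\le x^{-d/4}$. So weight $w$ contributes at most $2x^{wd/4}\le2e^{-wd/4}$. Sum over $w\ge r/2$, add \eqref{largew}, and sum over $g$.
\end{proof}

\subsection{Flat vectors and poor rows}

Fix a set $W$ of $\lceil\eps n\rceil$ columns. These columns will never be shuffled, so that any property read from them survives the shuffling.

A one of $M$ in position $(i,j)$ is {\it repeated} if column $j$ has another one in the group containing $i$. It is {\it free} if it is not repeated and $j\notin W$. A row is {\it poor} if it has more than $6\eps d$ ones in $W$ or more than $\eps d/10$ repeated ones. A row that is not poor has at least
$$d':=\lceil(1-7\eps)d\rceil$$
free ones. We call $y\in\F_2^n$ {\it flat} if
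$$\Delta(y):=\sum_{g=1}^{n'}\min\big(|I_g\cap y|,|I_g\setminus y|\big)<\gamma n.$$
Flatness is invariant under $y\mapsto y+\one$, and every $y$ with $|y|<\gamma n$ is flat. There are at most $2^{n/a}e^{H(\gamma)n}$ flat vectors.

\begin{prop}\label{p:E}
Let $\cE$ be the event that both of the following hold.
\begin{itemize}
\item[{\rm(E1)}] At most $\gamma n/8$ rows are poor.
\item[{\rm(E2)}] If $y$ is flat, $w_0<|y|\le n/2$ and $|S|\le2ad$, then $M^Ty$ is not constant on $W\setminus S$.
\end{itemize}
Then $\P(\cE^c)\le e^{-c\eps^2n}$ for an absolute constant $c>0$.
\end{prop}

\begin{proof}
We begin with (E1). In a fixed set of $q=\lceil\gamma n/16\rceil$ rows, each slot falls in $W$ with conditional probability at most $2\eps$. The probability that some $q$ rows have more than $6\eps d$ ones in $W$ each is therefore at most $2^n(e/3)^{6\eps qd}\le e^{-n}$.

Next split the groups into three batches of at most $n/2$ rows. Suppose that $\gamma n/16$ rows have more than $\eps d/10$ repeated ones each. Then in some batch at least $\eps\gamma nd/1000$ slots hold a column seen earlier in their own group. Each slot does so with conditional probability at most $6a/L$. The probability of this event is at most $3\cdot2^{nd}(6a/L)^{\eps\gamma nd/1000}\le e^{-n}$.

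For (E2), fix $y$, $S$ and the value of the constant. We show that $M^Ty$ takes this value on $W\setminus S$ with probability at most $e^{-c_0\eps^2n}$, where $c_0>0$ is absolute. Put $q=\lfloor\eps n/100\rfloor$.

\smallskip\noindent{\bf Case 1: $w_0<|y|\le\eps n/20$.}
Expose the rows of $y$, so that $\kappa\le1+\eps/10$. They have more than $q$ slots. Let $J\subset W\setminus S$ be the set of columns with wrong parity before the last $q$ slots. We may assume that $|J|\le q$. Call one of these slots a {\it return} if its column is held by an earlier one of them. Call it {\it fresh} if it is not a return and its column lies in $W\setminus(S\cup J)$.

A slot is fresh with conditional probability at least $1-\kappa(1-0.9\eps)\ge0.8\eps$. It is a return with conditional probability at most $\eps/50$. If all parities end up correct, there are at least as many returns as fresh slots. Then either there are at most $\eps q/2$ fresh slots or there are at least $\eps q/2$ returns. Chernoff's inequality gives the claim.

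\smallskip\noindent{\bf Case 2: $\eps n/20<|y|\le n/2$.}
Expose $q$ columns of $W\setminus S$ slot by slot, so that $\kappa\le1+\eps/50$. The last slot of a column falls in $y$ with conditional probability at most $\kappa/2$, and outside $y$ with conditional probability at most $\kappa(1-\eps/20)$. Thus each column has the required parity with conditional probability at most $1-\eps/50$. The claim follows.

\smallskip
There are at most $2\cdot2^{n/a}e^{H(\gamma)n+H(2a/L)n}\le e^{c_0\eps^2n/2}$ choices for $y$, $S$ and the constant. The union bound completes the proof.
\end{proof}

\section{Anti-concentration and shuffling}\label{s:anti}

\subsection{An anti-concentration property for permuted residues}\label{s:B}

Here we prove Theorem~B. We expand $\Phi$ in frequencies and separate two kinds. Frequencies with many distinct values are handled together by a second moment, which is small enough to pay for a union bound over all lifts. The remaining frequencies have two large level sets of opposite parity. Transpositions between those sets give decay for every lift at once.

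\begin{proof}[Proof of Theorem~B]
Write $e(t)=e^{2\pi it}$. For $u\in\Z_{2N}$, the average of $e(\theta u/2N)$ over even $\theta\in\Z_{2N}$ is $\ind\{N\mid u\}$. The average over odd $\theta$ is $(-1)^{u/N}\ind\{N\mid u\}$. Hence
\begin{equation}\label{fourier}
\Phi(x)=N^{-m}\sum_{\theta\in\Theta}e(-\theta\cdot v/2N)\,\varphi_x(\theta),\qquad
\varphi_x(\theta)=\E_\pi\, e(\theta\cdot X/2N),
\end{equation}
where $\Theta$ is the set of $\theta\in\Z_{2N}^m$ such that $\theta_i$ is odd exactly when $i\in B$.

Choose an integer $\lambda=\lambda(\eps,\delta)$ with $(\delta\lambda/e)^{\delta\eps/2}\ge8$. Call a value {\it heavy} for $\theta$ if it occurs at least $m/\lambda$ times among the coordinates. Let $\Theta_1$ consist of those $\theta\in\Theta$ that have both an even and an odd heavy value, and put $\Theta_2=\Theta\setminus\Theta_1$. Write $\Phi=\Phi_1+\Phi_2$ accordingly.

\smallskip\noindent{\bf The sum over $\Theta_2$.}
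Let $O(\theta)$ be the number of distinct rearrangements of $\theta$. Suppose that $x$ is uniform on $\Z_{2N}^{D\times m}$. By orthogonality in each of the $D$ rows of $x$, the expectation $\E_x\varphi_x(\theta)\overline{\varphi_x(\theta')}$ equals $O(\theta)^{-D}$ if $\theta'$ is a rearrangement of $\theta$, and is zero otherwise. Therefore
\begin{equation}\label{orbits}
N^{2m}\,\E_x|\Phi_2(x)|^2\le\sum O^{2-D},
\end{equation}
where the sum is over the rearrangement classes that meet $\Theta_2$, and $O$ is the size of the class.

We use two lower bounds on $O$. If $\theta\in\Theta_2$, then on one of the sets $B$ and $[m]\setminus B$, of size $q\ge\delta m$, every value occurs fewer than $m/\lambda$ times. So
$$O\ge\frac{q!}{(m/\lambda)^q}\ge(\delta\lambda/e)^{\delta m},\qquad\text{whence}\qquad O^{\eps D/2}\ge8^{mD}.$$
If $\theta$ has $j$ distinct values, then $O\ge m!/(m-j+1)!\ge(m/e)^{j-1}$. For large $m$ and $D$ this gives
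$$O^{(1-\eps/2)D-2}\ge(2N)^{j-1}.$$
There are at most $(2N)^j\binom{m-1}{j-1}$ classes with $j$ distinct values. Thus the sum in \eqref{orbits} is at most $N2^m8^{-mD}$. Each $\bar x$ has $2^{mD}$ lifts and $N\le m^D$, so
\begin{equation}\label{phi2}
N^m\,\E\max_x|\Phi_2(x)|\le\big(2^{mD}N2^m8^{-mD}\big)^{1/2}\le2^{-mD/2}.
\end{equation}

\smallskip\noindent{\bf The sum over $\Theta_1$.}
By inclusion--exclusion, the indicator of $\Theta_1$ is a signed sum of the indicators that all values in $V$ are heavy. Here $V\subset\Z_{2N}$ ranges over the sets of at most $\lambda$ values that contain both parities. For a given $V$, split further according to the level sets of the values in $V$. At each coordinate outside these level sets, expand
$$\ind\{\theta_i\notin V\}=1-\sum_{t\in V}\ind\{\theta_i=t\}.$$
This writes the indicator of $\Theta_1$ as a signed sum of at most $(2N+1)^\lambda(2\lambda+1)^m$ indicators of sets
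$$\{\theta\in\Theta:\ \theta_i=\theta_i^\circ\text{ for all }i\in J\}.$$
In each of them, $\theta^\circ\in\Z_{2N}^J$ has at least $m/\lambda$ even and at least $m/\lambda$ odd coordinates.

Fix such a set, assumed non-empty. Summing over the unrestricted coordinates, we see that its contribution to \eqref{fourier} is
$$N^{-|J|}\,\E_\pi\Big[\psi\cdot e\Big(\sum_{i\in J}\theta_i^\circ(X_i-v_i)/2N\Big)\Big].$$
Here $\psi$ is a function of $(X_i)_{i\notin J}$, and $|\psi|$ is the indicator that $X_i\equiv v_i\bmod N$ for all $i\notin J$.

Choose $\lceil m/\lambda\rceil$ disjoint pairs $(i,i')$ in $J$ with $\theta_i^\circ-\theta_{i'}^\circ$ odd. For every pair and every $l$, exchange $\pi_l(i)$ and $\pi_l(i')$ independently with probability $1/2$. This preserves the law of $\pi$ and the value of $\psi$. Averaging over one exchange produces a factor of modulus $|\cos(\pi u/2N)|$, where
$$u=(\theta_i^\circ-\theta_{i'}^\circ)(x_{l,\pi_l(i)}-x_{l,\pi_l(i')}).$$
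This modulus is at most
$$G(u):=\max\big(|\cos(\pi u/2N)|,\,|\sin(\pi u/2N)|\big),$$
which depends only on $u\bmod N$. So, for every lift $x$ of $\bar x$, the contribution has modulus at most $N^{-|J|}\E_\pi\big[|\psi|\prod G(u)\big]$, and this bound depends only on $\bar x$.

Now fix the permutations and average over $\bar x$. The factors involve disjoint sets of entries of $\bar x$, so they are independent. We have $\E|\psi|=N^{-(m-|J|)}$. Each $u$ is uniform modulo $N$, because odd numbers are invertible in $\Z_N$. By concavity of the cosine, $G(u)+G(u+N/2)\le2\cos(\pi/8)$. Hence $\E G(u)\le\cos(\pi/8)\le e^{-1/13}$. It follows that
$$N^m\,\E\max_x|\Phi_1(x)|\le(2N+1)^\lambda(2\lambda+1)^me^{-mD/(13\lambda)}\le e^{-mD/(20\lambda)}$$
for large $m$ and $D$. Together with \eqref{phi2}, this proves the theorem.
\end{proof}

\subsection{The shuffling}

We now describe the randomness to which Theorem~B will be applied. It extends the shuffling of \cite{Cook,LLTTY} from pairs of rows to groups.

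Let $\cF$ be the $\sigma$-field generated by the sets $S_g$ and the positions of all ones that are not free. It determines the columns of $M$ indexed by $W$, the poor rows, and hence the event $\cE$. For each group it also determines the set of columns of the free ones, and how many of them each row receives. Every assignment of these columns to the rows of the group, with the correct numbers, gives a matrix of $\Mc$ in the same atom of $\cF$. So, given $\cF$, these assignments are uniform and independent over the groups.

We shall also freeze the rows that can take part in a sparse relation. For $0\le g\le n'$ put
\begin{align*}
Y_g&=\{y\in\F_2^n:\ |y|\le w_0,\ M^Ty\text{ is constant outside }S_g\},\\
\widetilde Y_g&=\{y\in\F_2^n:\ |y|\le w_0,\ M^Ty\text{ is constant on }W\setminus S_g\}.
\end{align*}
On $\cE$, let $R_g$ be the union of the supports of the elements of $\widetilde Y_g$ and the set of poor rows. Outside $\cE$, put $R_g=[n]$. The set $R_g$ is $\cF$-measurable. Let $\cF_g$ be generated by $\cF$ and the rows of $M$ indexed by $R_g$. Given $\cF_g$, the blocks of rows $I_h\setminus R_g$, $1\le h\le n'$, are still independent, and each block distributes its free ones uniformly.

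\begin{lemma}\label{l:G}
On $\cE$ the following hold for every $g$.
\begin{itemize}
\item[{\rm(a)}] $Y_g$ is an $\cF_g$-measurable subspace that contains $Y_0$ and all vectors supported in $I_g$. Moreover, $I_g\subset R_g$ and $|R_g|\le\gamma n/4$.
\item[{\rm(b)}] The flat vectors $y$ for which $M^Ty$ is constant outside $S_g$ are exactly those in the disjoint union $Y_g\cup(Y_g+\one)$.
\end{itemize}
The events
$$\cG_g:=\cE\cap\{\dim Y_0\le r\}\cap\{\dim Y_g\le|I_g|+r\}$$
satisfy $\cG_g\in\cF_g$ and $\P(\bigcap_g\cG_g)\ge1-L^{-2kd}$.
\end{lemma}

\begin{proof}
The sum of two elements of $\widetilde Y_g$ has weight at most $2w_0<\gamma n$, so it is flat. By (E2) its weight is at most $w_0$. Thus $\widetilde Y_g$ and $Y_g$ are subspaces, and the support of $\widetilde Y_g$ has at most $2w_0$ elements. With (E1) this gives $|R_g|\le\gamma n/4$. The stated inclusions follow from the definitions and $2a\le w_0$. All elements of $Y_0$ and $Y_g$ are supported in $R_g$, which gives the measurability of $Y_g$ and of $\cG_g$.

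For (b), note that $M^T\one$ is constant, and apply (E2) to whichever of $y$ and $y+\one$ has weight at most $n/2$.

Finally, suppose that $\cE$ holds and $\dim Y_g>|I_g|+r$ for some $g\ge0$. The elements of $Y_g$ that vanish on $I_g$ form a subspace of dimension greater than $r$. It contains a vector of weight greater than $r/2$. The probability estimate now follows from Propositions~\ref{p:sparse}(ii) and~\ref{p:E}.
\end{proof}

\subsection{The first digit}

Theorem~B needs at least one random digit, so the first digit requires a separate argument. We call $z\in\F_2^n$ {\it balanced} if $3\eps n\le|z|\le(1-3\eps)n$.

\begin{lemma}\label{l:first}
Let $y,z\in\F_2^n$, where $y$ is not flat and $z$ is balanced. If $\phi$ is $\cF_g$-measurable and $|\phi|\le\ind_\cE$, then
$$\big|\E\big[\phi\,(-1)^{y^TMz}\big]\big|\le e^{-3n}.$$
\end{lemma}

\begin{proof}
Since $\Delta(y)\ge\gamma n$, we can fix $q=\lceil\gamma n\rceil$ disjoint pairs of rows $(i,i')$, each inside one group, with $y_i\ne y_{i'}$. Consider the pairs of slots $(i,l),(i',l)$ for $l\le d$. Call such a pair {\it mixed} if its two columns lie outside $W$ and $z$ takes different values on them. Call it {\it switchable} if, in addition, both ones are free and $i,i'\notin R_g$.

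Exchange the columns of the first switchable pair, if there is one. This preserves the atom of $\cF_g$ and the set of switchable pairs, and it changes the sign of $(-1)^{y^TMz}$. It is an involution on matrices with ordered rows. So it suffices to bound the probability that $\cE$ holds and no pair is switchable.

Expose the pairs of slots in turn; here $\kappa\le1+\eps/10$. The first slot of a pair avoids $W$ with conditional probability at least $1/2$. The second then has at least $1.9\eps n$ columns that make the pair mixed, and takes one of them with conditional probability at least $\eps$. By Chernoff's inequality, each pair of rows has at most $\eps d/5$ mixed pairs of slots with conditional probability at most $e^{-c\eps d}$. This happens for half or more of the $q$ pairs of rows with probability at most $2^qe^{-c\eps dq/2}\le e^{-3n}$.

Otherwise, on $\cE$, some pair of rows avoids $R_g$ and has more than $\eps d/5$ mixed pairs of slots. These two rows are not poor, so together they have at most $\eps d/5$ repeated ones. Hence some pair of slots is switchable.
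\end{proof}

\section{Invertibility of adjacency matrices}\label{s:inv}

An integer null vector may be constant modulo two. For that reason we work with the equation $Mz=b\one$, whose solutions may be shifted by constants. Summing its coordinates gives $d\sum_jz_j=nb$. Until Section~\ref{s:main} we fix integers $b$ and $s$ with
$$ds=nb.$$
All estimates will be uniform in $b$ and $s$.

\subsection{Notation}

Let $N=2^\ell$ with $\ell\ge0$, and let $z$ be a lift of $\bar z\in\Z_N^n$. If $(M\bar z)_i=b$ in $\Z_N$, we define the {\it carry}
$$\xi_i=\frac{(Mz)_i-b}{N}\in\F_2 .$$
For a set $y$ of such rows we put $\chi_y=\chi_y(M,z)=(-1)^{\sum_{i\in y}\xi_i}$.

We apply Theorem~B with $\delta=\gamma/8$, $D=d'$ and $\gamma a/2\le m\le2a$. For $1\le\ell\le K$ we have
$$2\le N\le L^{(1-11\eps)d}\le(\gamma a/2)^{(1-\eps)d'},$$
so its hypothesis on $N$ holds. Fix $\beta=\beta(\eps,\gamma)>0$ such that its conclusion gives the bound $N^{-m}e^{-4\beta ad}$ throughout this range. The lower bounds on $d$ and $L$ may depend on $\beta$. Put $\tau=e^{-\beta ad}$.

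\begin{defi}\label{d:bias}
Let $\ell\ge1$, $0\le g\le n'$ and $1\le h\le n'$, and put $A=I_h\setminus R_g$. A set $B\subset A$ is {\rm admissible} if $|B|\ge\gamma a/4$ and $|A\setminus B|\ge\gamma a/4$. For $\bar z\in\Z_N^n$, let $\Omega=\Omega_{g,h}(\bar z)$ be the event that $(M\bar z)_i=b$ for all $i\in A$. We say that $\bar z$ is {\rm $(g,h)$-biased} if, for some admissible $B$ and some lift $z$ of $\bar z$,
$$\big|\E[\ind_\Omega\,\chi_B\mid\cF_g]\big|>\tau\,\P(\Omega\mid\cF_g).$$
\end{defi}

This condition is $\cF_g$-measurable. It involves $M$ only through $\cF$ and the rows of $I_h$, so it is also $\cF_h$-measurable. It involves $\bar z$ only through the coordinates in $S_h$, and $b$ only through $b\bmod N$.

For $\ell\ge1$, let $\cZ_\ell^g$ be the random set of all $z\in\Z_{2^\ell}^n$ such that
\begin{itemize}
\item $Mz=b\one$ and $\sum_jz_j=s$ in $\Z_{2^\ell}$;
\item $z\bmod2$ is balanced;
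\item $z\bmod2^{\ell'}$ is not $(g,h)$-biased for any $h$ and any $1\le\ell'<\ell$.
\end{itemize}

A {\it test function} of level $\ell$ for $g$ is a function $f(M,z)\ge0$ of $M\in\Mc$ and $z\in\Z_{2^\ell}^n$ that is $\cF_g$-measurable for each $z$, and depends on $z$ only through the coordinates in $S_g$. Let $\|f\|$ be its maximum over $M\in\cG_g$ and all $z$. We compare the two quantities
\begin{align*}
\mu_\ell^g(f)&=\E\Big[\ind_{\cG_g}\sum_{z\in\cZ_\ell^g}f(M,z)\Big],\\
\nu_\ell^g(f)&=\E\Big[\ind_{\cG_g}|Y_g|^\ell\,2^{-\ell n}\sum_{z\in\Z_{2^\ell}^n}f(M,z)\,\ind\{(Mz)_i=b\text{ for all }i\in I_g\}\Big].
\end{align*}
The first involves solutions of the whole system. In the second, $z$ is uniform and only the equations of one group are imposed.

\subsection{Lifting solutions}

The following proposition is the central step of the proof.

\begin{prop}\label{p:lift}
For $0\le g\le n'$, $1\le\ell\le K$ and every test function $f$ of level $\ell$ for $g$,
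$$\mu_\ell^g(f)\le\nu_\ell^g(f)+\ell\,4^{r\ell}e^{-n/3}\|f\|.$$
\end{prop}

\begin{proof}
We omit the superscript $g$. For a test function $f$ of level $\ell+1\ge1$, define a test function of level $\ell$ by
$$Tf(M,\bar z)=|Y_g|\,2^{-n}\sum_{z\text{ a lift of }\bar z}f(M,z)\,\ind\{(Mz)_i=b\text{ for all }i\in I_g\}.$$
Then $\nu_{\ell+1}(f)=\nu_\ell(Tf)$. On $\cG_g$, the relations modulo two among the rows of $I_g$ belong to $Y_0$. So these rows have rank at least $|I_g|-r$ over $\F_2$, and at most a fraction $2^{r-|I_g|}$ of the lifts satisfy their equations. Therefore
\begin{equation}\label{Tnorm}
\|Tf\|\le4^r\|f\|\qquad\text{and}\qquad\nu_\ell(1)\le4^{r\ell}.
\end{equation}
We shall prove, for $f$ of the appropriate level, that
\begin{align}
\mu_1(f)&\le\nu_1(f)+e^{-n/3}\|f\|,\label{base}\\
\mu_{\ell+1}(f)&\le\mu_\ell(Tf)+e^{-n}\|f\|\,\mu_\ell(1)\qquad(1\le\ell<K).\label{step}
\end{align}
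The proposition follows from these by induction, since \eqref{Tnorm} and the inductive hypothesis give $\mu_\ell(1)\le2\cdot4^{r\ell}$.

Let $N=2^\ell$ with $\ell\ge0$, and let $\bar z\in\Z_N^n$ satisfy $M\bar z=b\one$ and $\sum_j\bar z_j=s$. Let $\mathcal L(\bar z)$ be the set of its $2^{n-1}$ lifts whose coordinates sum to $s$ in $\Z_{2N}$. For $z\in\mathcal L(\bar z)$ we have
$$\sum_i\big((Mz)_i-b\big)\equiv ds-nb=0\pmod{2N}.$$
So $\sum_i\xi_i=0$, which means that $\chi_{y+\one}=\chi_y$. We use the expansion
\begin{equation}\label{expand}
\ind\{Mz=b\one\}=\ind\{\xi=0\}=2^{-n}\sum_{y\in\F_2^n}\chi_y .
\end{equation}

\smallskip\noindent{\bf Flat characters.}
We claim that, for every $M\in\cG_g$ and every $\bar z$ as above,
\begin{equation}\label{flat}
2^{-n}\sum_{z\in\mathcal L(\bar z)}f(M,z)\sum_{y\text{ flat}}\chi_y(M,z)\le Tf(M,\bar z).
\end{equation}
Let $u\in\F_2^n$ have even weight and vanish on $S_g$. Replacing $z$ by $z+Nu$ preserves $\mathcal L(\bar z)$ and $f$, and multiplies $\chi_y$ by $(-1)^{(M^Ty)\cdot u}$. So the terms with a given $y$ sum to zero unless $M^Ty$ is constant outside $S_g$. By Lemma~\ref{l:G}(b), the left side of \eqref{flat} equals
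$$2^{1-n}\sum_{z\in\mathcal L(\bar z)}f(M,z)\sum_{y\in Y_g}\chi_y
=|Y_g|\,2^{1-n}\sum_{z\in\mathcal L(\bar z)}f(M,z)\,\ind\{\xi\perp Y_g\}.$$
The condition $\xi\perp Y_g$ implies that $\xi_i=0$ for all $i\in I_g$. Also, since $S_g\ne[n]$, the restriction to $S_g$ of a uniform element of $\mathcal L(\bar z)$ is a uniform lift of the restriction of $\bar z$. This proves \eqref{flat}.

\smallskip\noindent{\bf Proof of \eqref{base}.}
Here $N=1$. Insert \eqref{expand} into the definition of $\mu_1(f)$. If the sum over $z$ included the unbalanced vectors, then by \eqref{flat} the flat characters would contribute at most $\nu_0(Tf)=\nu_1(f)$. Removing the unbalanced vectors changes this contribution by at most
$$2^{-n}\cdot2e^{H(3\eps)n}\cdot2^{n/a}e^{H(\gamma)n}\|f\|\le e^{-n/2}\|f\|.$$
By Lemma~\ref{l:first}, the other characters contribute at most $2^{-n}4^ne^{-3n}\|f\|$. This gives \eqref{base}.

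\smallskip\noindent{\bf Proof of \eqref{step}.}
For $\bar z\in\Z_N^n$, let $\mathcal A(\bar z)$ be the event that $\cG_g$ holds, $\bar z\in\cZ_\ell$, and $\bar z$ is not $(g,h)$-biased for any $h$. By \eqref{expand},
$$\mu_{\ell+1}(f)=2^{-n}\sum_{\bar z}\ \sum_{z\in\mathcal L(\bar z)}\ \sum_{y\in\F_2^n}\E\big[\ind_{\mathcal A(\bar z)}\,f(M,z)\,\chi_y(M,z)\big],$$
where $\bar z$ ranges over the vectors with coordinate sum $s$. By \eqref{flat} and $Tf\ge0$, the flat characters contribute at most $\mu_\ell(Tf)$.

Now fix $z$ and a vector $y$ that is not flat, and put $A_h=I_h\setminus R_g$. On $\cE$ we have
$$\sum_h\min\big(|A_h\cap y|,|A_h\setminus y|\big)\ge\Delta(y)-|R_g|\ge3\gamma n/4 .$$
The indices $h$ for which $A_h\cap y$ is not admissible contribute at most $\gamma n/4$ to this sum. Every other index contributes at most $a$. So $A_h\cap y$ is admissible for at least $\gamma n/(2a)$ indices $h$.

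The event $\mathcal A(\bar z)$ is the intersection of an $\cF_g$-measurable event with the events $\Omega_{g,h}(\bar z)$, $1\le h\le n'$. The function $f(M,z)$ and the carries of the rows in $R_g$ are $\cF_g$-measurable, and the blocks $A_h$ are independent given $\cF_g$. Conditioning on $\cF_g$ and applying Definition~\ref{d:bias} in each admissible block, we obtain
$$\big|\E\big[\ind_{\mathcal A(\bar z)}\,f\,\chi_y\big]\big|\le\tau^{\gamma n/(2a)}\,\|f\|\,\P(\mathcal A(\bar z)).$$
Finally, $\tau^{\gamma n/(2a)}=e^{-\beta\gamma nd/2}\le e^{-2n}$ and $\sum_{\bar z}\P(\mathcal A(\bar z))\le\mu_\ell(1)$. So the characters that are not flat contribute at most $2^{n-1}e^{-2n}\|f\|\mu_\ell(1)$. This proves \eqref{step}.
\end{proof}

\subsection{Biased solutions}

Proposition~\ref{p:lift} concerns solutions with no bias at lower levels. We now use it to show that a first bias is very unlikely.

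\begin{lemma}\label{l:bias}
Let $1\le\ell\le K$, $0\le g\le n'$ and $1\le h\le n'$. For $\bar z\in\Z_{2^\ell}^n$, let $f_{g,h}(M,\bar z)$ be the indicator that $\bar z$ is $(g,h)$-biased. Then
$$\mu_\ell^h(f_{g,h})\le e^{-\beta ad}.$$
\end{lemma}

\begin{proof}
As noted after Definition~\ref{d:bias}, $f_{g,h}$ is a test function for $h$. The error term in Proposition~\ref{p:lift} is at most $e^{-n/4}$. So it suffices to prove that $\nu_\ell^h(f_{g,h})\le e^{-2\beta ad}$.

Let $N=2^\ell$ and $A=I_h\setminus R_g$, and let $\bar z$ be uniform on $\Z_N^n$ and independent of $M$. Let $\Omega=\Omega_{g,h}(\bar z)$, and let $\Omega'$ be the event that $(M\bar z)_i=b$ for all $i\in I_h\setminus A$. Let $\mathcal I\in\cF_g$ be the event that the rows of $I_h\setminus A$ have rank at least $|I_h\setminus A|-r$ over $\F_2$. On $\cG_h$ the event $\mathcal I$ holds and $|Y_h|^\ell\le N^{|I_h|+r}$. For fixed $\bar z$, Definition~\ref{d:bias} gives
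$$f_{g,h}\,\P(\Omega\mid\cF_g)\le\tau^{-1}\sum_{B}\max_z\big|\E[\ind_\Omega\chi_B\mid\cF_g]\big|,$$
where $B$ is admissible and $z$ is a lift of $\bar z$. Consequently,
\begin{equation}\label{nu}
\nu_\ell^h(f_{g,h})\le\tau^{-1}N^{|I_h|+r}\ \E\Big[\ind_{\mathcal I}\sum_B\E_{\bar z}\Big(\ind_{\Omega'}\max_z\big|\E[\ind_\Omega\chi_B\mid\cF_g]\big|\Big)\Big].
\end{equation}

No row of $A$ is poor. Order the free ones of each row of $A$ at random. For $l\le d'$, call the set of columns in the $l$-th places the $l$-th {\it layer}. Condition, in addition to $\cF_g$, on the layers and on the positions of all other ones in the rows of $I_h$. By Jensen's inequality, this can only increase the right side of \eqref{nu}.

The layers are disjoint, and they are now assigned to the rows of $A$ by independent uniform bijections. So the conditional expectation of $\ind_\Omega\chi_B$ is the quantity $\Phi(x)$ of Theorem~B, with $m=|A|$ and $D=d'$. Here $x$ is the restriction of $z$ to the layers, and $v_i$ is $b$ minus the sum of $z_j$ over the other ones $(i,j)$ of row $i$.

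The columns of the layers carry no other ones in the group $I_h$. Hence $\Omega'$ and $v\bmod N$ depend only on the coordinates of $\bar z$ outside the layers. Changing the lift of these coordinates changes $\Phi$ at most by a sign. Averaging first over the coordinates in the layers, we obtain the factor $N^{-|A|}e^{-4\beta ad}$ from Theorem~B.

Rows that are independent modulo two define a surjective map modulo $N$. So on $\mathcal I$ we have $\P_{\bar z}(\Omega')\le N^{r-|I_h\setminus A|}$. There are at most $4^a$ sets $B$, and \eqref{nu} yields
$$\nu_\ell^h(f_{g,h})\le\tau^{-1}N^{2r}4^ae^{-4\beta ad}\le e^{-2\beta ad}.\qedhere$$
\end{proof}

\subsection{Proof of the main theorem}\label{s:main}

\begin{proof}[Proof of Theorem~A]
{\bf The upper bound.}
Put $N=2^K$ and consider the lattice
$$\Lambda=\{z\in\Z^n:\ Mz\text{ is a constant vector}\}.$$
Suppose that $M$ has corank $k'\ge k$. Since $M\one=d\one$, the lattice $\Lambda$ is the set of integer points of a rational subspace of dimension $k'+1$. So its image in $\Z_{2^\ell}^n$ has $2^{\ell(k'+1)}$ elements for every $\ell$.

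Suppose first that the image of $\Lambda$ modulo two contains no balanced vector. This image contains $\one$, so its elements of weight less than $3\eps n$ form a subspace of dimension $k'$. By Proposition~\ref{p:sparse}(i), applied to $M^T$, this has probability at most $L^{-(1-2\eps)kd}$.

Otherwise, at least $(N/2)^{k+1}$ residues modulo $N$ of vectors in $\Lambda$ are balanced modulo two. If $z\in\Lambda$, $Mz=b\one$ and $s=\sum_jz_j$, then $ds=nb$, and hence
$$(b,s)=\frac{t}{\gcd(n,d)}\,(d,n)\qquad\text{for some }t\in\Z .$$
The sets $\cZ_\ell^g$ with $\ell\le K$ depend only on $t\bmod N$. So we need only consider the $N$ pairs $(b,s)$ with $0\le t<N$. By Lemma~\ref{l:G} we may assume that all the events $\cG_g$ hold, at a cost of $L^{-2kd}$. There are two cases.

\smallskip\noindent{\bf Case 1.}
One of these residues $z$ has a $(g,h)$-biased reduction modulo $2^\ell$, for some $g$, $h$ and $1\le\ell<K$. For this $z$ choose $\ell$ minimal over all $g$ and $h$. Then $z\bmod2^\ell$ belongs to $\cZ_\ell^h$, so it is counted by $\mu_\ell^h(f_{g,h})$. By Lemma~\ref{l:bias} and a union bound over $t,\ell,g,h$, this case has probability at most
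$$NKn^2e^{-\beta ad}\le L^{-2kd}.$$

\smallskip\noindent{\bf Case 2.}
Each of these residues belongs to $\cZ_K^0$ for some $t$. For every $t$, Propositions~\ref{p:lift} and~\ref{p:sparse}(i) give
$$\mu_K^0(1)\le\E\big[\ind_{\cG_0}N^{\dim Y_0}\big]+1\le2+\sum_{j=1}^r\big(NL^{-(1-2\eps)d}\big)^j\le3 .$$
By Markov's inequality, this case has probability at most $3N(2/N)^{k+1}$.

\smallskip
Since $N\ge L^{(1-11\eps)d}/2$, adding the contributions gives
$$\P\{\rk M\le n-k\}\le L^{-(1-12\eps)kd}.$$
As $\eps$ can be arbitrarily small, this is the required upper bound.

\smallskip\noindent{\bf The lower bound.}
We estimate the probability that the first $k+1$ rows are equal. For $d$-element sets $A_1,\dots,A_{k+1}$, let $Q(A_1,\dots,A_{k+1})$ be the number of matrices in $\Mc$ whose first rows have these supports. Suppose that $A_i\ne A_1$. Choose $j\in A_1\setminus A_i$ and $j'\in A_i\setminus A_1$. We claim that replacing $j'$ by $j$ in $A_i$ decreases $Q$ by a factor of at most $2k+6$.

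For a matrix counted before the replacement, let $u$ and $v$ be the numbers of rows below the first $k+1$ that have the patterns $(1,0)$ and $(0,1)$ in the columns $j,j'$. Then $v\le u+k+1$. Since $d>k+1$, column $j$ has a one in a lower row. Apply \eqref{mckay}, conditioning on the first $k+1$ rows and on column $j$. It shows that $u\ge1$ for at least half of these matrices.

Now fix all the other columns, and suppose that $u\ge1$. The two columns can be filled in $\binom{u+v}{u}$ ways before the replacement, and in $\binom{u+v}{u-1}$ ways after it. The ratio of the second number to the first is $u/(v+1)\ge1/(k+3)$. This proves the claim.

At most $kd$ replacements make all the sets equal to $A_1$. Summing over $A_1,\dots,A_{k+1}$, we obtain
$$\P\{\text{the first }k+1\text{ rows are equal}\}\ge(2k+6)^{-kd}\binom nd^{-k}\ge\big((2k+6)eL\big)^{-kd}.$$
For large $L$ this is at least $L^{-(1+\eps)kd}$.
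\end{proof}

\begin{proof}[Proof of the Corollary]
We may assume that $d\le n/2$. Let $C_0\ge3$ be a constant for which Theorem~A holds with $\eps=1/2$ and $k=1$. If $C_0\le d\le n/C_0$, then
$$p_{n,d}\le L^{-d/2}\le(eL)^{-d/4}\le\binom nd^{-1/4}.$$
For each fixed $d\ge3$, Huang \cite{Huang} proved that $p_{n,d}=O(n^{-c_d})$ with $c_d>0$. This covers $3\le d<C_0$, where $\binom nd\le n^{C_0}$. Finally, Jain, Sah and Sawhney \cite{JSS} proved that $p_{n,d}\le2e^{-c_\lambda n}$ whenever $\min(d,n-d)\ge\lambda n$, with $c_\lambda>0$ depending only on $\lambda$. Since $\binom nd\le2^n$, this covers $d>n/C_0$.
\end{proof}

\end{document}
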